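# A short 3-adic proof of the singularity bound for random sign matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ be the probability that an $n\times n$ matrix with independent uniform $\pm1$ entries is singular. We give a short, self-contained proof that $P_n\le 2^{-n+O(n/\log n)}$. This contains the bound $(3/4+o(1))^n$ of Tao and Vu, and also the optimal rate $(1/2+o(1))^n$ of Tikhomirov. The proof reduces an integer normal vector modulo a suitable power of 3. It uses no Fourier analysis, no theorem of Littlewood–Offord or Freiman type, and no nets.

## 1. Introduction

### Previous results

Komlós [8] proved that $P_n\to0$, and Kahn, Komlós and Szemerédi [7] proved that $P_n=O(0.999^n)$. The main theorem of Tao and Vu [10] is
$$P_n\le(3/4+o(1))^n. \tag{1}$$
Bourgain, Vu and Wood [1] lowered the base to $1/\sqrt2$. These two proofs compare the rows with sparser random vectors by Fourier analysis. They then use Freiman's theorem to count the hyperplanes for which the comparison gains too little.

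Tikhomirov [11] obtained the optimal base $1/2$, working in the geometric framework of Rudelson and Vershynin [9]. His proof uses a decomposition of the sphere, nets, operator norm bounds, the Lévy–Kolmogorov–Rogozin inequality, randomized rounding, and a three-stage averaging theorem for functions on $\mathbb Z$. Jain, Sah and Sawhney [6] extended the method to general finitely supported distributions.

The strongest result is in a recent preprint of Hu, Song and Wu [5]. They add a high-moment Fourier argument to this framework and obtain $P_n=(2+o(1))n^22^{-n}$.

### What is new

We prove the following from first principles.

**Theorem 1.** $P_n\le 2^{-n+O(n/\log n)}$. In particular, (1) holds.

The first two rows are equal with probability $2^{-n}$, so Theorem 1 also gives $P_n=(1/2+o(1))^n$. The contribution is the proof, since the bound itself follows from [5]. We do not recover the polynomial factor in [5] or the singular value estimates in [5, 11].

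Two devices make the proof short. To our knowledge, both are new in this problem.

1. **The scale of the normal vector is measured 3-adically.** We reduce it modulo the first power of 3 at which its signed sums are noticeably concentrated. Reduction preserves linear equations exactly, so there is no approximation error. This removes the nets, the rounding and the norm bounds.
2. **A bounded potential controls the averaging process.** The potential is the mean of $e^{-f}$, where $f$ is the density of a random signed sum. It lets us count concentrated vectors in a single pass.

Several ideas come from Tikhomirov [11]: choosing a threshold scale, counting the concentrated vectors at that scale with a superexponential saving, and tracing a large value backwards through successive averages. Our potential plays the role of his $\ell^2$ decrement. Counting kernel vectors after modular reduction appears in [3, 4], among other places. The graph diameter bound inside Lemma 4 is classical; see [2]. No result from these papers is assumed.

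### Notation

Let $X=(\xi_1,\dots,\xi_n)$ be uniform on $\{-1,1\}^n$. Throughout, $q\in\{3,9,27,\dots\}$. For $v$ in $\mathbb Z^n$ or $(\mathbb Z/q\mathbb Z)^n$, put
$$\rho_q(v)=\mathbb P(X\cdot v\equiv0 \bmod q).$$
We call an integer, or a residue modulo $q$, a *unit* if it is not divisible by 3. Logarithms are natural unless a base is shown. We set
$$\eta=8n^{-1/6}.$$

## 2. Reduction to a counting problem

The following proposition is proved in Section 4.

**Proposition 2.** Let $t\ge0$ be an integer and suppose $q\le2^{\,n-t-2\sqrt n}$. Then at most $8^n\eta^tq^n$ vectors $v\in(\mathbb Z/q\mathbb Z)^n$ have at least $2\sqrt n$ unit coordinates and satisfy $\rho_q(v)>4/q$.

**Proof of Theorem 1.** Let $n$ be large and put $t=\lceil42n/\log n\rceil$, so that $\eta^t=e^{-(7+o(1))n}$. Let $Q$ be the largest power of 3 not exceeding $2^{\,n-t-2\sqrt n}$.

Let $X_1,\dots,X_n$ be the rows of the matrix. As a function of $X_1,\dots,X_{n-1}$, choose a vector $a\in\mathbb Z^n$ orthogonal to these $n-1$ rows whose coordinates have greatest common divisor 1. Consider two events:

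- $E_1$: the vector $a$ has fewer than $2\sqrt n$ unit coordinates.
- $E_2$: the vector $a$ has at least $2\sqrt n$ unit coordinates, and $\rho_Q(a)>4/Q$.

In a singular matrix, some row lies in the span of the others. By symmetry, and because $X_n$ is independent of $a$,
$$P_n\le n\,\mathbb P(X_n\cdot a=0)\le n\,\mathbb E\rho_Q(a)\le n\Big(\frac4Q+\mathbb P(E_1)+\mathbb P(E_2)\Big). \tag{2}$$

*The event $E_1$.* Here $u=a\bmod3$ is nonzero and has fewer than $2\sqrt n$ nonzero coordinates. There are at most $(2n+1)^{2\sqrt n}$ such vectors $u$. Each satisfies $\rho_3(u)\le1/2$, because flipping $\xi_i$ changes $X\cdot u$ whenever $u_i\ne0$. Since $a$ is orthogonal to $n-1$ independent rows, a union bound gives
$$\mathbb P(E_1)\le(2n+1)^{2\sqrt n}\,2^{-(n-1)}.$$

*The event $E_2$.* Let $q\le Q$ be the least power of 3 with $\rho_q(a)>4/q$. Then $q\ge9$, and minimality gives
$$\frac4q<\rho_q(a)\le\rho_{q/3}(a)\le\frac{12}q.$$
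Thus $a\bmod q$ is one of the vectors $v$ counted in Proposition 2, and it also satisfies $\rho_q(v)\le12/q$. A fixed such $v$ is orthogonal modulo $q$ to $X_1,\dots,X_{n-1}$ with probability at most $(12/q)^{n-1}$. A union bound over $q$ and $v$ gives
$$\mathbb P(E_2)\le\sum_{q\le Q}8^n\eta^tq^n\Big(\frac{12}q\Big)^{n-1}
=96^n\eta^t\sum_{q\le Q}\frac q{12}\le192^n\eta^t\le2^{-n}.$$
Here the sums run over powers of 3, and we used $Q\le2^n$ and $e^7>384$.

Finally, $4/Q\le12\cdot2^{-n+t+2\sqrt n}$. Substituting these three bounds into (2) proves the theorem. ∎

## 3. Two lemmas on averaging

Let $G=\mathbb Z/q\mathbb Z$, and write $\mathbb E_x$ for the average over $x\in G$. A *density* is a function $f:G\to[0,\infty)$ with $\mathbb E_xf(x)=1$. If $f$ is a density and $h\in G$, then so is
$$T_hf(x)=\tfrac12\big(f(x-h)+f(x+h)\big).$$

Given a density $f$, put $g=e^{-f/2}$ and define
$$d_f(h)=\Big(\mathbb E_x\big(g(x+2h)-g(x)\big)^2\Big)^{1/2},\qquad
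S(f)=\{h\in G:\ d_f(h)\le n^{-1/4}\}.$$
Translation invariance and the triangle inequality give
$$d_f(-h)=d_f(h),\qquad d_f(h+h')\le d_f(h)+d_f(h').$$
The set $S(f)$ is therefore symmetric, and it contains 0.

The first lemma says that almost every step of an averaging process lies in the current set $S(f)$.

**Lemma 3.** Let $f_0$ be a density, let $w_1,\dots,w_k\in G$, and put $f_j=T_{w_j}f_{j-1}$. Then fewer than $2\sqrt n$ indices $j$ satisfy $w_j\notin S(f_{j-1})$.

**Proof.** Let $\Phi(f)=\mathbb E_xe^{-f(x)}$, which lies in $(0,1]$. Apply the identity
$$\tfrac12(e^{-r}+e^{-s})-e^{-(r+s)/2}=\tfrac12\big(e^{-r/2}-e^{-s/2}\big)^2$$
with $r=f(x+h)$ and $s=f(x-h)$, and average over $x$. This gives
$$\Phi(f)-\Phi(T_hf)=\tfrac12d_f(h)^2.$$
So $\Phi(f_j)$ never increases, and it drops by more than $1/(2\sqrt n)$ whenever $w_j\notin S(f_{j-1})$. ∎

The second lemma says that if $S(f)$ is large and generates $G$, then $f$ is rarely large.

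**Lemma 4.** Let $f$ be a density such that $S(f)$ contains a unit. Then at least one of the sets $S(f)$ and $\{x:f(x)>3\}$ has at most $\eta q$ elements.

**Proof.** Write $S=S(f)$, $|S|=\alpha q$ and $|\{x:f(x)>3\}|=\beta q$.

Join two elements of $G$ when their difference lies in $S$. This graph is connected, since a unit generates $G$. Given $h\in G$, let $z_0,\dots,z_\ell$ be a shortest path from 0 to $h$. The sets $z_0+S,\ z_3+S,\ z_6+S,\dots$ are pairwise disjoint, since an intersection would shorten the path. Hence $\ell\le3/\alpha$, and subadditivity gives
$$d_f(h)\le3n^{-1/4}/\alpha\qquad\text{for every }h\in G.$$

By Markov's inequality, $f\le2$ on at least half of $G$. So for at least a proportion $\beta$ of the pairs $(x,y)\in G^2$, one of $f(x),f(y)$ is at most 2 and the other exceeds 3. For these pairs,
$$|g(x)-g(y)|\ge e^{-1}-e^{-3/2}>1/7.$$
Since $h\mapsto2h$ is a bijection of $G$, we obtain
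$$\frac\beta{49}\le\mathbb E_{x,y}\big(g(x)-g(y)\big)^2=\mathbb E_h\,d_f(h)^2\le\frac9{\alpha^2\sqrt n}.$$
Thus $\min(\alpha,\beta)^3\le\alpha^2\beta\le441/\sqrt n<\eta^3$. ∎

## 4. Proof of Proposition 2

Let $f_0=q\mathbf 1_{\{0\}}$. To a sequence $w_1,\dots,w_n\in G$ we associate the densities $f_j=T_{w_j}f_{j-1}$. Explicitly,
$$f_j(x)=q\,\mathbb P(\xi_1w_1+\dots+\xi_jw_j=x).$$
The function $f_j$ depends only on $w_1,\dots,w_j$, and it is unaffected by changing their signs.

Let $v$ be a vector counted in the proposition. We will reorder its coordinates and change their signs to obtain a sequence $w$ in which $t$ of the terms have at most $\eta q$ possible values, given the earlier terms.

**Step 1: reorder.** Split the coordinates of $v$ into two queues, the units and the non-units, each in its original order. Having chosen $w_1,\dots,w_{j-1}$, choose $w_j$ as follows. If a non-unit remains and $S(f_{j-1})$ contains some unit of $G$, take the next non-unit. Otherwise take the next unit.

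This rule never calls on an empty queue. Indeed, while non-units remain, each unit $w_j$ that we take lies outside $S(f_{j-1})$. By Lemma 3 this happens fewer than $2\sqrt n$ times, so the units cannot run out before the non-units do.

The resulting sequence has the following property for every $j$:
$$w_j\in S(f_{j-1})\quad\Longrightarrow\quad S(f_{j-1})\text{ contains a unit}. \tag{3}$$
This is immediate if $w_j$ is a unit, and otherwise it follows from the rule.

**Step 2: trace the large value backwards.** We have $f_n(0)=q\rho_q(v)>4$. Put $x_n=0$. For $j=n,\dots,1$, let $x_{j-1}$ be one of the points $x_j\pm w_j$ at which $f_{j-1}$ is largest. The numbers $y_j=f_j(x_j)$ then satisfy
$$y_0\ge y_1\ge\dots\ge y_n>4.$$
Since $f_0$ vanishes away from 0, this forces $x_0=0$ and $y_0=q$.

Change the signs of the $w_j$ so that $x_j=x_{j-1}+w_j$ for all $j$. This preserves every $f_j$. It also preserves (3), because the sets $S(f_j)$ are symmetric. Now $x_j=w_1+\dots+w_j$, and
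$$y_j=\tfrac12\big(y_{j-1}+f_{j-1}(x_{j-1}+2w_j)\big).$$

Whenever $f_{j-1}(x_{j-1}+2w_j)\le3$, we get $y_j-3\le\frac12(y_{j-1}-3)$. The sequence $y_j-3$ is nonincreasing, starts below $q$, and ends above 1. So this happens for fewer than $\log_2q$ indices $j$.

By Lemma 3, fewer than $2\sqrt n$ indices have $w_j\notin S(f_{j-1})$. After discarding both kinds of index, at least $n-\log_2q-2\sqrt n\ge t$ remain. By (3), each remaining index $j$ satisfies
$$S(f_{j-1})\text{ contains a unit},\qquad w_j\in S(f_{j-1}),\qquad f_{j-1}(w_1+\dots+w_{j-1}+2w_j)>3. \tag{4}$$

**Step 3: count.** We count the sequences $w\in G^n$ that satisfy (4) for at least $t$ indices. Choose a set $J$ of $t$ such indices, in at most $2^n$ ways, and then choose $w_1,\dots,w_n$ in order.

Suppose $j\in J$ and $w_1,\dots,w_{j-1}$ have been chosen, so that $f_{j-1}$ is determined. The second condition in (4) leaves $|S(f_{j-1})|$ values for $w_j$. The third leaves $|\{x:f_{j-1}(x)>3\}|$ values, since 2 is invertible in $G$. By the first condition and Lemma 4, one of these two numbers is at most $\eta q$.

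For $j\notin J$ there are at most $q$ values. The number of sequences $w$ is therefore at most
$$2^n(\eta q)^tq^{n-t}=2^n\eta^tq^n.$$

Finally, $v$ is determined by $w$, the sign changes made in Step 2, and the set of positions of the units in $v$. This is because Step 1 preserved the order within each queue. So each $w$ arises from at most $4^n$ vectors $v$, and there are at most $8^n\eta^tq^n$ such vectors. ∎

This completes the proof of Theorem 1.
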